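\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\IH}{\mathsf{IH}}
\renewcommand{\H}{\mathsf{H}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\uu}{\mathfrak{u}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title[Noether--Lefschetz cycles and cusp forms]{Noether--Lefschetz cycles on the moduli space\\ of abelian varieties and cusp forms on $\GL_{2n}$}
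\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt

\begin{abstract}
Canning, Oprea, and Pandharipande showed that the product class $[\A_1\times \A_5]$ is not tautological, and proposed to enlarge the tautological ring of $\A_g$ by Noether--Lefschetz loci. We prove that the enlargement is superexponential. The loci of non-simple abelian varieties, decorated by Chern classes of Hodge bundles, span a subspace of the cohomology of $\A_g$ of dimension $\exp\big(\frac14 g^2\log g+O(g^2)\big)$, whereas the tautological ring has dimension $2^{g-1}$.

The new classes come from level one automorphic forms of symplectic type. To each such form on $\GL_{2s}$ of a suitable weight, we attach a Hecke equivariant map $\H^*(\A_g)\to \H^*(\A_{g-2s})$. The map sends a product class to a smaller product class times a critical $L$-value. For $s\le r<g/2$, every one of these forms therefore appears in the single class $[\A_r\times \A_{g-r}]$.
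\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Tautological rings}
Let
$$\A_g=[\Gamma\backslash \mathfrak H_g]\, ,\qquad \Gamma=\Sp_{2g}(\zz)\, ,$$
be the moduli stack of complex principally polarized abelian varieties of dimension $g$. The Chern classes $\lambda_i$ of the Hodge bundle $\mathbb E$ generate the tautological ring $\R^*(\A_g)$, which has dimension $2^{g-1}$ by van der Geer \cite{vdG}.\footnote{Chow groups have coefficients in $\qq$. Cohomology has coefficients in $\cc$, so that Hecke eigenspaces are available. The dimension of a span of cycle classes is the same over $\qq$ and over $\cc$.}

Canning, Oprea, and Pandharipande \cite{COP} proved that $[\A_1\times \A_5]$ lies outside $\R^*(\A_6)$, and they introduced two larger rings,
$$\R^*(\A_g)\subset \R^*_{\mathrm{pr}}(\A_g)\subset \R^*_{\mathrm{NL}}(\A_g)\subset \CH^*(\A_g)\, .$$
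The first adjoins the product loci, and a count of its linear generators gives $\dim \R^*_{\mathrm{pr}}(\A_g)\le 3^{g-1}$. The second adjoins all the Noether--Lefschetz loci, of which there are infinitely many. How many of their classes are independent, and which part of the cohomology of $\A_g$ do they explain?

\subsection{Non-simple abelian varieties}
For $0\le r\le g/2$, consider the moduli stack of pairs $(X,B)$, where $X\in \A_g$ and $B\subset X$ is an abelian subvariety of dimension $r$. Its connected components $\NL_\delta$ are indexed by the $\Gamma$-orbits $\delta$ of symplectic subspaces of $\qq^{2g}$ of dimension $2r$. Each component has a finite map
$$\iota_\delta:\NL_\delta\to \A_g$$
of codimension $r(g-r)$, and one of the components is $\A_r\times \A_{g-r}$. For $r\ge1$, these are the loci of type (i) in the list of Debarre and Laszlo, see \cite[Theorem 13]{COP}. The subvariety $B$ and its complement split the Hodge bundle as $\iota_\delta^*\mathbb E=\mathbb E'\oplus \mathbb E''$. We define
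\begin{itemize}
\item $\N_{g,r}\subset \H^{2r(g-r)}(\A_g)$ to be the span of the classes $\iota_{\delta*}[\NL_\delta]$ for the given $r$,
\item $\N^*(\A_g)\subset \H^*(\A_g)$ to be the span of the classes $\iota_{\delta*}\mathsf P$ for all $r$ and $\delta$, where $\mathsf P$ is any polynomial in the Chern classes of $\mathbb E'$ and $\mathbb E''$.
\end{itemize}
All these classes come from $\R^*_{\mathrm{NL}}(\A_g)$.

\subsection{Main result}
The implied constants in the paper are absolute.

\begin{thm}\label{growth}
For $g\ge 2$, we have
$$\log \dim \N^*(\A_g)=\frac14\, g^2\log g+O(g^2)\, .$$
Moreover, for $\sqrt g\le r<g/2$,
$$\log \dim \N_{g,r}=\frac{r^2}{2}\log (rg)+O(r^2)\, .$$
\end{thm}

The cohomology of $\A_g$ thus contains at least $g^{(1/4+o(1))g^2}$ independent algebraic classes. The tautological and product classes account for a vanishing fraction of them. In fact, no list of exponentially many cycles can generate them.

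\begin{cor}\label{gens}
Every set of homogeneous algebra generators of $\R^*_{\mathrm{NL}}(\A_g)$, or of $\CH^*(\A_g)$, has at least $g^{g/2}e^{-O(g)}$ elements.
\end{cor}

\subsection{Cusp forms}
We prove Theorem \ref{growth} by finding the Hecke eigenvalues carried by the cycles. By a \emph{cusp form} on $\GL_n$, we mean a cuspidal automorphic representation $\pi$ of $\PGL_n$ over $\qq$ which is unramified at every prime. Let $c_p(\pi)$ be the multiset of its Satake eigenvalues at $p$. We write $L(z,\pi)$ for the finite part of the standard $L$-function, with center $z=\frac12$.

A cusp form $\pi$ on $\GL_{2n}$ is \emph{symplectic} if its exterior square $L$-function has a pole at $1$. We say $\pi$ has \emph{weights} $w_1>\cdots>w_n>0$ if $w_i\in \frac12+\zz$ and the infinitesimal character of $\pi_\infty$ is $\{\pm w_i\}$. For $w=(w_1>\cdots>w_s)$, let $\T(w)$ be the finite set of formal sums
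$$\tau=\pi_1\oplus\cdots\oplus \pi_k$$
of symplectic cusp forms whose sets of weights partition $\{w_1,\ldots,w_s\}$. Put $L(z,\tau)=\prod_j L(z,\pi_j)$. The weights relevant to $\A_g$ decrease in steps of $2$:
$$\T_{g,s}=\T\Big(g-\frac12,\ g-\frac52,\ \ldots,\ g-2s+\frac32\Big)\, ,\qquad 0\le s\le \frac g2\, .$$
The set $\T_{g,0}$ consists of the empty sum, and $\T_{g,1}$ is the set of normalized eigenforms in the space $S_{2g}$ of classical cusp forms of weight $2g$ for $\SL_2(\zz)$.

The spherical Hecke algebra $\TT_g$ of $\Sp_{2g}$ acts on $\H^*(\A_g)$. A character of $\TT_g$ is a family of semisimple conjugacy classes in $\SO_{2g+1}(\cc)$, one for each prime. We describe such families by \emph{parameters} $\psi=\bigoplus_i \pi_i[d_i]$. The eigenvalues of $\pi[d]$ at $p$ are
$$x\,p^{\frac{d-1}{2}-j}\, ,\qquad x\in c_p(\pi)\, ,\quad 0\le j<d\, .$$
We write $[d]$ when $\pi$ is the trivial character of $\GL_1$, and $\tau[2]=\bigoplus_j\pi_j[2]$. A parameter \emph{occurs} in a cohomology class if the class has a nonzero component in the corresponding generalized eigenspace. The only parameter which occurs in a tautological class is $[2g+1]$.

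\subsection{Product loci and $L$-values}
The geometric input is the following formula.

\begin{thm}\label{formula}
Let $1\le s\le g/2$ and $\tau\in \T_{g,s}$. There is a linear map
$$\Lambda_\tau:\H^{*}(\A_g)\to \H^{*-2s(g-s)}(\A_{g-2s})$$
with the following properties:
\begin{enumerate}
\item[\textnormal{(i)}] $\Lambda_\tau\circ T=\phi_\tau(T)\circ \Lambda_\tau$ for all $T\in \TT_g$, where $\phi_\tau:\TT_g\to \TT_{g-2s}$ is the homomorphism which acts on characters by $\psi\mapsto \tau[2]\oplus \psi$.
\item[\textnormal{(ii)}] For each $s\le r\le g/2$, there is a constant $\kappa\neq 0$ such that
$$\Lambda_\tau[\A_r\times \A_{g-r}]=\kappa\cdot L\Big(g-2r+\frac12\, ,\,\tau\Big)\cdot [\A_{r-s}\times \A_{g-r-s}]\, .$$
\end{enumerate}
\end{thm}

For $r<g/2$, the $L$-value is a convergent Euler product and cannot vanish. For $\tau\in \T_{g,s}$, let
$$\psi_\tau=\tau[2]\oplus[2g-4s+1]\, .$$

\begin{thm}\label{spectrum}
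Let $0\le r\le g/2$.
\begin{enumerate}
\item[\textnormal{(i)}] If $r<g/2$, then $\psi_\tau$ occurs in $[\A_r\times \A_{g-r}]$ for every $s\le r$ and every $\tau\in \T_{g,s}$.
\item[\textnormal{(ii)}] If $r<g/2$ and $\tau\in \T_{g,r}$, then the $\psi_\tau$-eigenspace of the pure cohomology $\H^{2r(g-r)}_{\mathrm{pure}}(\A_g)$ is a line contained in $\N_{g,r}$. In particular, the eigenspace is algebraic.
\item[\textnormal{(iii)}] Every parameter which occurs in a class $\iota_{\delta*}\mathsf P$ with $\dim B=r$ has the form
\begin{equation}\label{even}
\pi_1[2k_1]\oplus\cdots\oplus \pi_\ell[2k_\ell]\oplus[2m+1]\, ,\qquad m\ge g-2r\, ,
\end{equation}
where the $\pi_i$ are symplectic cusp forms.
\end{enumerate}
\end{thm}

Taking only sums of forms on $\GL_2$ in part (i), we obtain the explicit bound
\begin{equation}\label{explicit}
\dim \N_{g,r}\ \ge\ \sum_{s=0}^r \#\T_{g,s}\ \ge\ \sum_{s=0}^{r}\ \prod_{i=0}^{s-1}\dim S_{2g-4i}\, ,\qquad r<\frac g2\, .
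\end{equation}
For $r$ near $g/2$, the right side is already $g^{g/2}e^{O(g)}$. The much larger dimension in Theorem \ref{growth} is due to cusp forms of high rank.

Theorem \ref{formula}, Theorem \ref{spectrum}(i), and \eqref{explicit} do not use Arthur's endoscopic classification \cite{Ar}. The other results do. The inputs left open in \cite{Ar} are supplied by the preprints \cite{AGIKMS,HD}.

\subsection{Earlier work}
Previous results on non-tautological Noether--Lefschetz classes concern $r=1$. After \cite{COP}, Iribar L\'opez \cite{IL} proved that $[\A_1\times \A_{g-1}]$ is non-tautological in Chow for $g=12$ and for even $g\ge 16$. Garc\'ia, Greer, and Iribar L\'opez \cite{GGI} and Yao \cite{Yao} showed that the generating series of the $r=1$ cycles is a modular form of weight $2g$ in cohomology, so $\dim \N_{g,1}\le 1+\dim S_{2g}$. Equality is \cite[Conjecture 2]{GGI}, verified there for a range of $g$. The conjecture is the case $r=1$ of \eqref{explicit}. The parameters in the intersection cohomology of the Satake compactification are described by Ta\"ibi, see \cite{HT,CPT}.

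The closest antecedent of Theorem \ref{formula} is automorphic. Ginzburg, Rallis, and Soudry \cite{GRS} expressed the period over $\Sp_{2r}\times \Sp_{2r}$ of a residual representation of $\Sp_{4r}$ by a linear period on $\GL_{2r}$. Friedberg, Ginzburg, and Offen \cite{FGO} extended the construction to $\Sp_{2r}\times \Sp_{2g-2r}$, for cusp forms with a linear period. To pass from an invariant functional to a cycle class, one must also evaluate the functional on a specific vector at the real place, and know that the resulting class survives on the open space $\A_g$ (see \cite{RS} for the latter problem). We instead compute with the cycle itself at the Borel--Serre boundary, without Eisenstein series. The appearance there of cycles with coefficients is parallel to the work of Funke and Millson \cite{FM} on orthogonal groups. The relation between modular symbols on $\GL_{2n}$ and $L$-values is quoted from \cite{FJ,AG,GR,Sun,JST}.

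Cusp forms were counted by means of definite lattices, in small rank, by Chenevier and Renard \cite{CR}. We need an estimate which is uniform in the rank and in the weight. Our argument uses the averaging method of Conway and Thompson \cite[Chapter II, \S9]{MH}, and is in the spirit of Bannai's work \cite{Ba} on lattices without automorphisms. For forms of trivial infinitesimal character, a lower bound is given in \cite{LB}.

\subsection{Open questions}
All our arguments take place in cohomology. The socle conjectures in Chow \cite[Conjectures 10 and 12]{COP} and the modularity conjecture in Chow \cite[Conjecture 1]{GGI} are not settled here. For the full ring $\R^*_{\mathrm{NL}}(\A_g)$, Theorem \ref{growth} gives only a lower bound. We also do not decide whether the parameters \eqref{even} with some $k_i\ge 2$ occur.

\subsection{Plan of the paper}
In Section \ref{boundary}, we restrict the product classes to a face of the Borel--Serre boundary. Theorem \ref{formula} is proven in Section \ref{symbols}, and Theorem \ref{spectrum} in Section \ref{hecke}. Symplectic cusp forms are counted in Section \ref{counting}. Theorem \ref{growth} and Corollary \ref{gens} are deduced in Section \ref{final}.

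\section{Product loci at the boundary}\label{boundary}

\subsection{Overview}
We show that a product class restricts to a sum of totally geodesic cycles with coefficients in the cohomology of a nilpotent Lie algebra. We then prove that the coefficient has a nonzero projection to the summand which supports $\tau$.

\subsection{The boundary face}
Fix $\tau=\pi_1\oplus\cdots\oplus\pi_k\in \T_{g,s}$, where $\pi_j$ is a cusp form on $\GL_{2n_j}$. Then $s=\sum n_j$. Let $m=g-2s$. Decompose the standard symplectic lattice as
$$\V=\zz^{2g}=E_1\oplus\cdots\oplus E_k\oplus \V_0\oplus E_k^\vee\oplus\cdots\oplus E_1^\vee\, ,$$
where $E_j$ and $E_j^\vee$ are dual isotropic coordinate sublattices of rank $2n_j$, and $\V_0$ is symplectic of rank $2m$. We grade $\V$ by
$$\deg E_j=-\deg E_j^\vee=k+1-j\, ,\qquad \deg \V_0=0\, .$$

Let $P=UM$ be the parabolic subgroup which stabilizes the flag $I_j=E_1\oplus\cdots\oplus E_j$. Its Levi factor is
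$$M=\GL(E_1)\times\cdots\times \GL(E_k)\times \Sp(\V_0)\, .$$
The complexified Lie algebra $\uu$ of $U$ is the part of positive degree in $\mathfrak{sp}_{2g}=\Sym^2\V_\cc$. Let
$$\Gamma_M=\prod_j \SL_{2n_j}(\zz)\times \Sp_{2m}(\zz)\, ,\qquad \Gamma_P=U(\zz)\rtimes \Gamma_M\subset \Gamma\, .$$
Let $X_n$ be the space of positive definite forms on $\rr^n$ modulo scalars. The horospherical decomposition reads
$$\mathfrak H_g=U(\rr)\times X_M\times A\, ,\qquad X_M=\prod_j X_{2n_j}\times \mathfrak H_m\, ,\qquad A=\rr_{>0}^k\, .$$
The group $\Gamma_P$ acts trivially on $A$, and $\Gamma_P\backslash(U(\rr)\times X_M)$ fibers over $\Gamma_M\backslash X_M$ in compact nilmanifolds.

The $U(\rr)$-invariant forms on $U(\rr)\times X_M$ are $\Omega^*(X_M)\otimes \wedge^*\uu^\vee$. By Nomizu's theorem, they compute the cohomology of the total space of the fibration, with or without compact supports. Since $\wedge^*\uu^\vee$ is a complex of semisimple $M$-modules, we obtain the standard decomposition \cite{Sch}
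\begin{equation}\label{nomizu}
\H^*(\Gamma_P)=\bigoplus_q \H^{*-q}\big(\Gamma_M,\H^q(\uu)\big)\, .
\end{equation}

\subsection{Restriction of the product class}
Let $\mathcal I_r\subset \Gamma$ be the set of involutions $\sigma$ whose eigenlattices satisfy
$$\V=\V^+\oplus \V^-\, ,\qquad \operatorname{rank}\V^-=2r\, .$$
The set $\mathcal I_r$ is a single conjugacy class, and $\A_r\times \A_{g-r}$ is the quotient by $\Gamma$ of the disjoint union of the fixed loci $\mathfrak H_g^\sigma$ for $\sigma\in \mathcal I_r$.

For $\mathbf a=(a_1,\ldots,a_k)$ with $0\le a_j\le 2n_j$ and $0\le r-\sum a_j\le m$, choose a diagonal element $\sigma_{\mathbf a}\in \mathcal I_r$ whose $(-1)$-eigenlattice on $E_j$ has rank $a_j$. For $\sigma=\sigma_{\mathbf a}$, the fixed subspace $\uu^\sigma$ is a subalgebra of the nilpotent algebra $\uu$. Hence the line
$$\det (\uu/\uu^\sigma)^\vee\subset \wedge^*\uu^\vee$$
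consists of cocycles.

\begin{prop}\label{restrict}
Under \eqref{nomizu}, the restriction of $[\A_r\times \A_{g-r}]$ to $\Gamma_P$ is
$$\sum_{\sigma=\sigma_{\mathbf a}}\big[\Gamma_M^\sigma\backslash X_M^\sigma\, ,\,\eta_\sigma\big]\, ,$$
where the term indexed by $\sigma$ is the class of the cycle $\Gamma_M^\sigma\backslash X_M^\sigma$ with coefficient $\eta_\sigma\in \H^*(\uu)$, and $\eta_\sigma$ is represented by a generator of $\det(\uu/\uu^\sigma)^\vee$.
\end{prop}

\begin{proof}
The restriction is the class of the cycle $\Gamma_P\backslash\bigsqcup_{\sigma\in\mathcal I_r}\mathfrak H_g^\sigma$ in $\Gamma_P\backslash \mathfrak H_g$. We first discard the involutions which do not lie in $P$.

A point of $\mathfrak H_g$ determines a Euclidean norm on $\V_\rr$, and an element of $\Gamma$ fixing the point is an isometry. Let $a_y\in A$ act on the degree $d$ part of $\V_\rr$ by $y^d$, and let $C\subset U(\rr)\times X_M$ be compact. Consider the norms attached to points of $C\times\{a_y\}$ as $y\to\infty$. The standard basis vectors of $I_j$ have length at most a constant times $y^{-(k+1-j)}$. A vector of $\V\smallsetminus I_j$ has its lowest graded component in degree at most $k-j$. That component is a nonzero lattice vector and is unchanged by $U$. The length of the vector is therefore at least a positive constant times $y^{-(k-j)}$. For large $y$, every isometry of $\V$ must then preserve each $I_j$. Hence $\mathfrak H_g^\sigma$ misses $C\times\{a_y\}$ unless $\sigma\in P$.

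Every homology class of $\Gamma_P\backslash \mathfrak H_g$ is represented in the image of $C\times\{a_y\}$ for some $C$ and all $y$. So the involutions outside $P$ contribute zero.

Next, let $\sigma\in \mathcal I_r\cap P$. The projectors $\frac12(1\pm\sigma)$ are integral and $I_j$ is saturated, so $I_j=I_j^+\oplus I_j^-$. The $I_j^\pm$ are flags of saturated isotropic sublattices in the unimodular lattices $\V^\pm$. Symplectic bases of $\V^\pm$ adapted to these flags give an element of $P(\zz)$ which conjugates $\sigma$ to a unique $\sigma_{\mathbf a}$. After changing signs of basis vectors, we may take the element in $\Gamma_P$. The $\Gamma_P$-orbits in $\mathcal I_r\cap P$ are thus represented by the $\sigma_{\mathbf a}$.

For $\sigma=\sigma_{\mathbf a}$, we have $\mathfrak H_g^\sigma=U^\sigma(\rr)\times X_M^\sigma\times A$. To integrate a compactly supported $U(\rr)$-invariant form over $\Gamma_P^\sigma\backslash (U^\sigma(\rr)\times X_M^\sigma)$, we first integrate over the compact fiber $U^\sigma(\zz)\backslash U^\sigma(\rr)$. The fiber integral is the contraction with a generator of $\det \uu^\sigma$. The Poincar\'e dual of this generator in $\wedge^*\uu^\vee$ generates $\det(\uu/\uu^\sigma)^\vee$.
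\end{proof}

\subsection{The Kostant summand}
For a symplectic cusp form $\pi$ with weights $w_1>\cdots>w_n$, let $W_\pi$ be the irreducible algebraic representation of $\PGL_{2n}$ with infinitesimal character $\{\pm w_i\}$. Define a representation of $M$, trivial on $\Sp(\V_0)$, by
$$W=\bigotimes_{j=1}^k\Big(W_{\pi_j}\otimes \det{}^{-b_j}\Big)\, ,\qquad b_j=m+n_j+2\sum_{i>j}n_i\, .$$

We recall Kostant's theorem \cite{Ko}. Choose a maximal torus of $M$ with the usual coordinates $\epsilon_1,\ldots,\epsilon_g$. Let $\rho=(g,g-1,\ldots,1)$, and let $\rho_U$ be half the sum of the roots of $\uu$. The $M$-module $\H^*(\uu)$ is multiplicity free. For each signed permutation $\nu$ of $\rho$, it has a summand $W_\nu$ with infinitesimal character $\nu-\rho_U$. Moreover, if
$$\uu_\nu=\bigoplus_{(\alpha,\nu)<0}\uu_\alpha\, ,$$
then $\det \uu_\nu\subset\wedge^*\uu$ consists of cycles, and generates the summand $W_\nu^\vee$ of the homology $\H_*(\uu)$.

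Assume $s\le r\le g/2$. We call $\sigma=\sigma_{(n_1,\ldots,n_k)}$ the \emph{balanced} involution. Write $E_j^\pm$ and $\V_0^\pm$ for its eigenspaces.

\begin{prop}\label{kostant}
The representation $W$ is a summand of $\H^*(\uu)$. For the balanced involution $\sigma$, the projection of $\eta_\sigma$ to $W$ is nonzero. The group $\GL(E_j^+)\times \GL(E_j^-)$ acts on the projection by the character
\begin{equation}\label{char}
(\det E_j)^{-b_j}\cdot\big(\det E_j^+/\det E_j^-\big)^{g-2r}\, .
\end{equation}
\end{prop}

\begin{proof}
Since $\dim E_j^+=\dim E_j^-$, we can choose a basis $e_1,\ldots,e_{2s}$ of $I_k\otimes \cc$, compatible with the blocks $E_j$, such that $\sigma$ interchanges $e_{2i-1}$ and $e_{2i}$. On $\V_0$, we take a symplectic basis of eigenvectors. The involution $\sigma$ normalizes the resulting maximal torus of $M$. It interchanges $\epsilon_{2i-1}$ and $\epsilon_{2i}$ for $i\le s$, and fixes the other coordinates.

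Let $\xi_1,\ldots,\xi_s$ list the weights of $\pi_1$, then those of $\pi_2$, and so on. Set $\nu=\nu^-+\nu^+$, where
$$\nu^-=(\xi_1,-\xi_1,\ldots,\xi_s,-\xi_s,0,\ldots,0)\, ,\qquad \nu^+=\big(\tfrac12,\ldots,\tfrac12,m,m-1,\ldots,1\big)\, .$$
Then $\sigma\nu^\pm=\pm\nu^\pm$. The numbers $\xi_i\pm\frac12$ are exactly $m+1,\ldots,g$, so $\nu$ is a signed permutation of $\rho$. On the block $E_j$, the coordinates of $\rho_U$ all equal $b_j+\frac12$. Therefore $W_\nu=W$.

We claim that
\begin{equation}\label{transverse}
\uu=\uu^\sigma\oplus \uu_\nu\, .
\end{equation}
The roots of $\uu$ fixed by $\sigma$ are $\alpha=\epsilon_{2i-1}+\epsilon_{2i}$. For these, $(\alpha,\nu)=1$, and the root vector $e_{2i-1}e_{2i}\in \Sym^2\V_\cc$ is fixed by $\sigma$. So $\uu_\alpha$ lies in $\uu^\sigma$ and not in $\uu_\nu$. For any other root $\alpha$ of $\uu$, there are two cases:
\begin{itemize}
\item if $\alpha$ involves only $\epsilon_1,\ldots,\epsilon_{2s}$, then $|(\alpha,\nu^-)|\ge 2$ and $|(\alpha,\nu^+)|\le 1$,
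\item otherwise, $|(\alpha,\nu^-)|\ge m+\frac32$ and $|(\alpha,\nu^+)|\le m+\frac12$.
\end{itemize}
In both cases $|(\alpha,\nu^-)|>|(\alpha,\nu^+)|$, so $(\alpha,\nu)$ and $(\sigma\alpha,\nu)$ have opposite signs. Exactly one of the two root lines in the plane $\uu_\alpha\oplus\uu_{\sigma\alpha}$ belongs to $\uu_\nu$, and it is complementary to the line fixed by $\sigma$. The claim follows.

By \eqref{transverse}, the cocycle $\eta_\sigma$ is nonzero on the cycle $\det\uu_\nu$. Since the class of the cycle lies in $W^\vee$, the projection of $\eta_\sigma$ to $W$ is nonzero.

Finally, $\uu/\uu^\sigma$ is the part of positive degree in $\V^+_\cc\otimes \V^-_\cc$. Let $d=\deg E_j$. The space $E_j^\mp$ is tensored there with the part of $\V^\pm$ of degree $>-d$, and its dual with the part of degree $>d$. The exponent of $\det E_j^\mp$ in $\det(\uu/\uu^\sigma)$ is therefore
$$n_j+2\sum_{i>j}n_i+\dim \V_0^\pm=b_j\pm(g-2r)\, ,$$
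because $\dim \V_0^+=2(g-r-s)$ and $\dim\V_0^-=2(r-s)$. Dualizing gives \eqref{char}.
\end{proof}

\section{Modular symbols and $L$-values}\label{symbols}

\subsection{Overview}
The balanced term of Proposition \ref{restrict} is built from modular symbols for the subgroups $\GL_{n_j}\times\GL_{n_j}\subset \GL_{2n_j}$. We pair it with the cusp forms $\pi_j$ and prove Theorem \ref{formula}.

\subsection{Linear periods}
Let $Y_{2n}=\SL_{2n}(\zz)\backslash X_{2n}$. The subgroup $\GL_n\times \GL_n$ defines a proper oriented cycle $Z_n\to Y_{2n}$ of codimension $n^2$ and dimension $n^2+n-1$.

\begin{thm}[Friedberg--Jacquet, Ash--Ginzburg, Grobner--Raghuram, Sun, Jiang--Sun--Tian]\label{periods}
Let $\pi$ be a symplectic cusp form with weights $w_1>\cdots>w_n$.
\begin{enumerate}
\item[\textnormal{(i)}] For each integer $t$ with $|t|<w_n$, there is a unique line $\cc v_t\subset W_\pi$ on which $\GL_n\times \GL_n$ acts by $(\det_1/\det_2)^t$.
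\item[\textnormal{(ii)}] There is a Hecke eigenclass $\omega_\pi\in \H_c^{n^2+n-1}(Y_{2n},W_\pi^\vee)$, with the eigenvalues of $\pi$, such that for all $t$ as in \textnormal{(i)},
$$\int_{Z_n}\langle\omega_\pi,v_t\rangle=\kappa_{\pi,t}\cdot L\Big(t+\frac12\, ,\,\pi\Big)\, ,\qquad \kappa_{\pi,t}\ne 0\, .$$
\end{enumerate}
\end{thm}

Part (i) is \cite[Proposition 6.3.1]{GR}. For (ii), the form $\pi$ has a Shalika model by \cite{JS2}. The identity is then \cite[Theorem 6.7.1]{GR} for the twists $\pi\otimes|\det|^t$, following \cite{FJ,AG}. Since $\pi$ has level one, the local integral at each prime equals the local $L$-factor. The archimedean constant is nonzero by \cite{Sun}, see \cite{JST} for all critical points. The cuspidal classes of $\pi$ in this degree form a plane, and they lie in $\H^*_c$ because cusp forms decrease rapidly \cite{Bo}. Each $\kappa_{\pi,t}$ is a nonzero linear function on the plane, so a general $\omega_\pi$ works for all $t$. By the functional equation, the statement does not depend on the sign convention for $t$. For $n=1$, it is the classical formula for the periods of a cusp form along the imaginary axis.

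\subsection{Proof of Theorem \ref{formula}}
We restrict from $\Gamma$ to $\Gamma_P$, project the coefficients in \eqref{nomizu} to $W$, and apply the K\"unneth formula:
$$\H^*(\A_g)\to \H^*(\Gamma_P)\to \H^*(\Gamma_M,W)=\bigotimes_{j=1}^k\H^*(Y_{2n_j},W_{\pi_j})\otimes \H^*(\A_m)\, .$$
We then take the component of degree $n_j^2$ in the $j^{\text{th}}$ factor and pair it with $\omega_{\pi_j}$, for every $j$. The result is a homogeneous map
$$\Lambda_\tau:\H^*(\A_g)\to\H^*(\A_m)\, .$$

We first prove (i). By the Iwasawa decomposition, the cosets in a Hecke double coset have representatives in $P(\qq)$. Restriction to $\Gamma_P$ therefore intertwines $\TT_g$ with the Hecke algebra of $M$ through the unnormalized constant term map. In other words, Hecke eigenvalues are transferred from $M$ to $\Sp_{2g}$ by unnormalized parabolic induction. The Hecke algebra of $M$ preserves the summands of $\H^*(\uu)$ and the K\"unneth degrees.

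Because of the twist by $\det^{-b_j}$ in $W$, the pairing with $\omega_{\pi_j}$ is an eigenfunctional with the eigenvalues of $\pi_j\otimes|\det|^{b_j}$. The square root of the modulus character of $P$ is $\prod_j|\det_j|^{b_j+1/2}$. So the normalized inducing datum on $\GL(E_j)$ is $\pi_j\otimes|\det|^{-1/2}$. Together with its dual, it contributes $\pi_j[2]$ to the Satake parameter in $\SO_{2g+1}(\cc)$. Part (i) follows.

For (ii), we apply Proposition \ref{restrict}. The term indexed by $\mathbf a$ has K\"unneth degree $a_j(2n_j-a_j)$ in the $j^{\text{th}}$ factor, which equals $n_j^2$ only if $a_j=n_j$. So only the balanced involution contributes. For it,
$$\Gamma_M^\sigma\backslash X_M^\sigma=Z_{n_1}\times\cdots\times Z_{n_k}\times(\A_{r-s}\times \A_{g-r-s})\, .$$
Let $t=g-2r$. Then $0\le t\le m$, while all weights of $\tau$ are at least $m+\frac32$. Theorem \ref{periods} therefore applies to every $\pi_j$. By Proposition \ref{kostant} and the uniqueness in Theorem \ref{periods}(i), the projection of $\eta_\sigma$ to $W$ is a nonzero multiple of $v_t\otimes\cdots\otimes v_t$. Up to a nonzero constant, we find
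$$\Lambda_\tau[\A_r\times\A_{g-r}]=\prod_{j=1}^k\kappa_{\pi_j,t}\,L\Big(t+\frac12\, ,\,\pi_j\Big)\cdot[\A_{r-s}\times\A_{g-r-s}]\, .$$
The balanced term for $r=s$ has total degree $2s(g-s)$, and degree $0$ on $\A_m$. Hence $\Lambda_\tau$ lowers degrees by $2s(g-s)$. \qed

\section{The Hecke eigenvalues of Noether--Lefschetz cycles}\label{hecke}

\subsection{Overview}
We prove Theorem \ref{spectrum}. Part (i) follows from Theorem \ref{formula}. Parts (ii) and (iii) also require the automorphic description of intersection cohomology.

\subsection{Proof of Theorem \ref{spectrum}(i)}
The case $s=0$ is essentially known from \cite{CMOP}. We include the argument.

\begin{lem}\label{volume}
For $0\le a\le m/2$, there is a Hecke eigenfunctional $\ell$ on $\N_{m,a}$ with parameter $[2m+1]$ such that $\ell[\A_a\times\A_{m-a}]\ne0$.
\end{lem}

\begin{proof}
The case $a=0$ is clear. For $a>0$, let $\overline{\A}_m$ be a nonsingular toroidal compactification, and set
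$$\ell(x)=\int_{\overline{\A}_m}\overline x\cdot\lambda_m\lambda_1^e\, ,\qquad e=\binom a2+\binom{m-a}2\, ,$$
where $\overline x$ extends $x$. Two extensions differ by a Gysin image from the normalized boundary divisor \cite[Corollaire 8.2.8]{De}, on which $\lambda_m$ vanishes \cite{CMOP}. So $\ell$ is well defined.

By Mumford's proportionality theorem \cite{Mu}, $\ell[\NL_\delta]$ is the volume of $\NL_\delta$ times a constant independent of $\delta$. The constant is computed on the compact dual $\mathsf{LG}_a\times \mathsf{LG}_{m-a}$, a product of Lagrangian Grassmannians. There, $\pm\lambda_m$ is the class of $\mathsf{LG}_{a-1}\times\mathsf{LG}_{m-a-1}$, which has dimension $e$, and $-\lambda_1$ is ample. So the constant is nonzero. A Hecke operator multiplies the total volume of a cycle by its degree. The degree character is $[2m+1]$.
\end{proof}

Now let $1\le s\le r<g/2$ and $\tau\in\T_{g,s}$. Since $g-2r+\frac12>1$, the $L$-value in Theorem \ref{formula}(ii) is an absolutely convergent Euler product \cite{JS1}, and is nonzero. By Theorem \ref{formula}, the map $\Lambda_\tau$ sends the module $\TT_g\cdot[\A_r\times\A_{g-r}]$ into $\N_{g-2s,r-s}$. The composition $\ell\circ\Lambda_\tau$ is an eigenfunctional on this module with parameter $\psi_\tau$, and is nonzero on $[\A_r\times\A_{g-r}]$. Hence $\psi_\tau$ occurs. \qed

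\vspace{6pt}
The characters $\psi_\tau$ are pairwise distinct by the strong multiplicity one theorem for isobaric sums \cite{JS1}. Since Hecke operators preserve $\N_{g,r}$, we obtain \eqref{explicit}. For $g=2r$, the same proof shows that $\psi_\tau$ occurs in $[\A_r\times\A_r]$ whenever $L(\frac12,\tau)\ne0$.

\subsection{Intersection cohomology}
The pure cohomology $\H^*_{\mathrm{pure}}(\A_g)$ is the image of the cohomology of a nonsingular compactification, and contains all algebraic classes. It is a Hecke equivariant quotient of $\IH^*(\A_g^{\mathrm{Sat}})$, see \cite{Du}. We use the following description from the appendix of \cite{HT} and \cite[Section 2]{CPT}.

\begin{thm}[Arthur, Ta\"ibi]\label{ih}
There is a decomposition into Hecke eigenspaces
$$\IH^*(\A_g^{\mathrm{Sat}})=\bigoplus_\psi \IH^*_\psi\, ,\qquad \psi=\bigoplus_i\pi_i[d_i]\, ,$$
with the following properties:
\begin{enumerate}
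\item[\textnormal{(i)}] Each $\pi_i$ is a self-dual cusp form, symplectic exactly when $d_i$ is even. Its Satake eigenvalues have absolute value $1$.
\item[\textnormal{(ii)}] The numbers $w+\frac{d_i-1}2-j$, for $w$ in the infinitesimal character of $\pi_i$ and $0\le j<d_i$, are the integers $-g,\ldots,g$, each taken once.
\item[\textnormal{(iii)}] If the eigenvalues of $\psi$ at $p$ have absolute values $1,p^{\pm e_1},\ldots,p^{\pm e_g}$, then the Poincar\'e polynomial of $\IH_\psi^*$ is bounded coefficientwise by
$$q^{\binom{g+1}2}\prod_{a=1}^g\big(q^{e_a}+q^{-e_a}\big)\, .$$
In particular, $\dim\IH^*_\psi\le 2^g$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{spectrum}(ii)}
For $\tau\in\T_{g,r}$, the exponents $e_a$ of $\psi_\tau$ are $1,\ldots,g-2r$ together with $2r$ copies of $\frac12$. The lowest term of the polynomial in Theorem \ref{ih}(iii) has coefficient $1$ and degree
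$$\binom{g+1}2-\binom{g-2r+1}2-r=2r(g-r)\, .$$
So the $\psi_\tau$-eigenspace of $\H_{\mathrm{pure}}^{2r(g-r)}(\A_g)$ has dimension at most $1$. By part (i), it contains a nonzero element of $\N_{g,r}$. \qed

\subsection{Proof of Theorem \ref{spectrum}(iii)}
Suppose $\psi$ occurs in $\iota_{\delta*}\mathsf P$. The class is algebraic, so $\psi=\bigoplus_i\pi_i[d_i]$ is as in Theorem \ref{ih}. Let
$$\mathcal Y=\Sp_{2g}/(\Sp_{2r}\times\Sp_{2g-2r})$$
be the variety of symplectic subspaces of dimension $2r$. By strong approximation, the orbits of $K=\Sp_{2g}(\widehat\zz)$ on $\mathcal Y(\mathbb A_f)$ correspond to the $\Gamma$-orbits $\delta$ on $\mathcal Y(\qq)$. Sending the characteristic function of $\delta$ to $\iota_{\delta*}\mathsf P$ defines a map
$$C_c^\infty\big(\mathcal Y(\mathbb A_f)\big)^K\to\H^*(\A_g)\, .$$
The map is $\TT_g$-linear, because $\Sp_{2g}(\qq)$ permutes the subdomains $\mathfrak H_r\times\mathfrak H_{g-r}\subset\mathfrak H_g$ compatibly with the bundles $\mathbb E'$ and $\mathbb E''$. Hence the source has a nonzero $\psi$-eigenfunctional. For each prime $p$, we obtain a nonzero spherical eigenfunction on $\mathcal Y(\qq_p)$ with the eigenvalues of $\psi$.

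The eigenfunction generates a representation of finite length. An irreducible subrepresentation of it is a quotient of an unramified principal series with Satake parameter $\psi$. Dually, there is a nonzero map
$$C_c^\infty\big(\mathcal Y(\qq_p)\big)\to I(\chi)\, ,$$
where $I(\chi)$ is again an unramified principal series with that Satake parameter.

By a theorem of Sakellaridis \cite[Theorem 1.2.1]{Sak}, such a map exists only if $\chi$ is conjugate under the Weyl group to $p^\rho$ times an element of the subtorus of the dual torus spanned by the weight lattice of $\mathcal Y$. The weight lattice of the symmetric variety $\mathcal Y$ is spanned by $\epsilon_{2i-1}+\epsilon_{2i}$ for $1\le i\le r$. So $\chi$ is conjugate to
$$\big(x_1p^{g},\,x_1p^{g-1},\,\ldots,\,x_rp^{g-2r+2},\,x_rp^{g-2r+1},\,p^{g-2r},\,\ldots,\,p\big)$$
for some $x_i\in\cc^*$. The $2g+1$ eigenvalues of $\psi$ at $p$ therefore consist of
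\begin{equation}\label{pairs}
\text{the numbers $p^j$ for $|j|\le g-2r$, and $2r$ pairs of the form $\{y,py\}$}\, .
\end{equation}

Consider the sum of the numbers $(-1)^jx/|x|$ over all eigenvalues $x$ with $|x|=p^j$ and $j\in\zz$. Each pair in \eqref{pairs} contributes $0$. By Theorem \ref{ih}(i), the summands with $d_i$ even have no such eigenvalues. Computing the sum in two ways gives
\begin{equation}\label{signed}
\sum_{d_i\text{ odd}}(-1)^{\frac{d_i-1}2}\tr c_p(\pi_i)=(-1)^g\qquad\text{for all }p\, .
\end{equation}
The forms $\pi_i$ with $d_i$ odd are distinct by Theorem \ref{ih}(ii). The functions $p\mapsto\tr c_p(\pi)$ of distinct tempered cusp forms are linearly independent by Rankin--Selberg theory \cite{JS1}. So \eqref{signed} forces a single summand with $d_i$ odd, namely some $[2m+1]$. Since $p^{g-2r}$ is an eigenvalue, $m\ge g-2r$. \qed

\section{Counting symplectic cusp forms}\label{counting}

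\subsection{Overview}
We count cusp forms through definite lattices. The main task is to show that automorphisms of the lattices do not destroy the invariant vectors predicted by the mass formula.

\subsection{Even lattices of determinant $2$}
Throughout Section \ref{counting}, let $s\equiv 0,3\pmod 4$ and $n=2s+1$. The positive definite even lattices of rank $n$ and determinant $2$ form a single genus $\mathcal X_n$, with mass \cite{Gr}
$$\mathsf{mass}_n=\sum_{L\in\mathcal X_n}\frac1{|\SO(L)|}=2^{1-s}\prod_{i=1}^s|\zeta(1-2i)|\, .$$

Let $w=(w_1>\cdots>w_s>0)$ with $w_i\in\frac12+\zz$. Let $V_w$ be the irreducible representation of $\SO(n)$ with highest weight $\mu_i=w_i-(s-i)-\frac12$. Set
$$\mathsf M(w)=\bigoplus_{L\in\mathcal X_n}V_w^{\SO(L)}\, ,\qquad D(w)=\prod_i w_i\,\prod_{i<j}(w_i^2-w_j^2)\, .$$
Weyl's formula gives $\dim V_w=2^sD(w)/\prod_{i=1}^s(2i-1)!$. By the functional equation of $\zeta$,
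\begin{equation}\label{main}
\mathsf{mass}_n\cdot\dim V_w=2^{s+1}\prod_{i=1}^s\frac{\zeta(2i)}{(2\pi)^{2i}}\cdot D(w)=e^{O(s^2)}D(w)\, .
\end{equation}

The link with cusp forms is Arthur's multiplicity formula. It is proven for definite groups by Ta\"ibi \cite{Ta}, and made explicit in \cite{CR} and \cite[Section 8.5]{CL}.

\begin{thm}[Arthur, Ta\"ibi]\label{amf}
The space $\mathsf M(w)$ has a basis indexed by a subset of the parameters $\bigoplus_j\pi_j[d_j]$ with infinitesimal character $\{\pm w_i\}$, where $\pi_j$ is a self-dual cusp form, symplectic exactly when $d_j$ is odd. An element $\bigoplus_j\pi_j\in\T(w)$ belongs to the subset if and only if each $\pi_j$ carries an even number of the weights $w_i$ with $i\equiv s\pmod 2$.
\end{thm}

We call $w$ \emph{separated} if $w_i-w_{i+1}\ge2$ for all $i<s$ and $w_s\ge\frac32$. The weights of $\T_{g,s}$ are separated. For separated $w$, no two of the numbers $\pm w_i$ differ by $1$, so all $d_j$ equal $1$ in Theorem \ref{amf}. Hence
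\begin{equation}\label{tw}
\#\T(w)\ge\dim\mathsf M(w)\, .
\end{equation}

\begin{prop}\label{count}
There are absolute constants $C$ and $s_0$ such that:
\begin{enumerate}
\item[\textnormal{(i)}] $\dim\mathsf M(w)\le C^{s^2}D(w)$ for all $w$,
\item[\textnormal{(ii)}] $\dim\mathsf M(w)\ge C^{-s^2}D(w)$ if $w$ is separated and $s\ge s_0$.
\end{enumerate}
\end{prop}

\subsection{Automorphisms of typical lattices}
Let $\min L$ be the least value of $(x,x)$ on $L\smallsetminus\{0\}$.

\begin{lem}\label{siegel}
For large $n$, the lattices with $\min L\ge n/20$ carry at least half of the mass of $\mathcal X_n$.
\end{lem}

\begin{proof}
By Siegel's formula \cite{Si}, the weighted average over $\mathcal X_n$ of the number of vectors with $(x,x)=2t$ is
$$\frac{(2\pi)^{n/2}\,t^{n/2-1}}{\sqrt2\ \Gamma(n/2)}\cdot\mathfrak S(t)\, ,$$
where $\mathfrak S(t)$ is the singular series. Since $\det L=2$, the normalized Gauss sums of modulus $q$ have absolute value at most $\sqrt2\,q^{-n/2}$. For large $n$, we therefore have
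$$\mathfrak S(t)\le 1+\sqrt2\sum_{q\ge2}q^{1-n/2}\le2\, .$$
By Stirling's formula, the sum of the averages over $1\le t\le n/40$ is $O\big(\sqrt n\,(\pi e/10)^{n/2}\big)$, which tends to $0$.
\end{proof}

\begin{lem}\label{trace}
If $\min L\ge n/20$ and $1\ne\gamma\in\SO(L)$, then $|\tr\gamma|\le\frac{79}{80}\,n$.
\end{lem}

\begin{proof}
Let $F=1\pm\gamma$, which is nonzero since $n$ is odd. Let $N=L\cap\operatorname{Im}F_\rr$, and let $k\ge1$ be its rank. We write $\#$ for dual lattices. Since $L^\#/L=\zz/2$, we have $FL^\#\subset L$. The normal operator $F$ factors through the orthogonal projection to $N_\rr$, which maps $L^\#$ onto $N^\#$. Hence $FN^\#\subset N$, and
$$\det N=[N^\#:N]\le\big|\det F|_{N_\rr}\big|\le2^k\, .$$
Minkowski's bound gives $n/20\le\min N\le k(\det N)^{1/k}\le 2k$.

The endomorphism $F^*F=2\pm(\gamma+\gamma^{-1})$ is integral and positive semidefinite of rank $k$. The product of its nonzero eigenvalues is a positive integer, so their sum is at least $k$. Thus $2n\pm2\tr\gamma\ge k\ge n/40$.
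\end{proof}

\subsection{A character bound}
Let $\chi_w$ be the character of $V_w$.

\begin{lem}\label{character}
There is an absolute constant $c>0$ with the following property. If $n$ is large, $w$ is separated, and $\gamma\in\SO(n)$ satisfies $|\tr\gamma|\le\frac{79}{80}n$, then
$$|\chi_w(\gamma)|\le e^{-cn^2}\dim V_w\, .$$
\end{lem}

\begin{proof}
Let $u_1,\ldots,u_s$ be a Hermitian orthonormal basis of a maximal isotropic subspace of $\cc^n$. With $\mu_{s+1}=0$, a unit highest weight vector of $V_w$ is
$$v=\bigotimes_{i=1}^s(u_1\wedge\cdots\wedge u_i)^{\otimes(\mu_i-\mu_{i+1})}\, .$$
For $x\in\SO(n)$, let $G_i(x)$ be the $i\times i$ matrix with entries $\langle x^{-1}\gamma x\,u_a,u_b\rangle$. Then $|\det G_i(x)|\le1$. Since $w$ is separated, all $\mu_i-\mu_{i+1}\ge1$. By Schur's lemma, with $dx$ the Haar probability measure,
\begin{equation}\label{minor}
\frac{|\chi_w(\gamma)|}{\dim V_w}=\left|\int\langle x^{-1}\gamma x\,v,v\rangle\,dx\right|\le\int\prod_{s/4\le i\le s/2}|\det G_i(x)|\,dx\, .
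\end{equation}

Let $f_i(x)$ be the Hilbert--Schmidt norm of $G_i(x)$. Write $\gamma=t\cdot\mathrm{Id}+\gamma_0$ with $t=\frac1n\tr\gamma$, so $\|\gamma_0\|^2=n(1-t^2)$. The traceless matrices form the sum of two inequivalent irreducible representations of $\SO(n)$, each of dimension at least $\binom n2=ns$. By Schur orthogonality, each function $\langle x^{-1}\gamma_0x\,u_a,u_b\rangle$ has mean $0$ and mean square at most $(1-t^2)/s$. For $i\le s/2$, we obtain
$$\int f_i^2\,dx\le it^2+\frac{i^2(1-t^2)}s\le i\cdot\frac{1+t^2}2\le(0.994)^2\,i\, .$$

The function $f_i$ is $2$-Lipschitz for the Hilbert--Schmidt metric. By concentration of measure on $\SO(n)$ \cite{GM}, such a function exceeds its mean by $y$ on a set of measure $O(e^{-c_1ny^2})$, with $c_1>0$ absolute. So outside a set of measure $O(ne^{-c_2n^2})$, we have $f_i\le0.997\sqrt i$ for all $s/4\le i\le s/2$. There, the inequality of arithmetic and geometric means for the squared singular values gives
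$$|\det G_i|\le\big(f_i^2/i\big)^{i/2}\le(0.997)^i\, .$$
The integrand in \eqref{minor} is then at most $e^{-c_3n^2}$. On the exceptional set, it is at most $1$.
\end{proof}

\subsection{Proof of Proposition \ref{count}}
By Minkowski, a finite subgroup of $\GL_n(\zz)$ has order at most $(2n)!$. Hence
$$\dim\mathsf M(w)\le\#\mathcal X_n\cdot\dim V_w\le(2n)!\cdot\mathsf{mass}_n\cdot\dim V_w\, ,$$
and (i) follows from \eqref{main}.

For (ii), let $n$ be large and $\min L\ge n/20$. By Lemmas \ref{trace} and \ref{character},
$$\dim V_w^{\SO(L)}=\frac1{|\SO(L)|}\sum_{\gamma\in\SO(L)}\chi_w(\gamma)\ge\frac{\dim V_w}{|\SO(L)|}\Big(1-(2n)!\,e^{-cn^2}\Big)\ge\frac{\dim V_w}{2\,|\SO(L)|}\, .$$
By Lemma \ref{siegel}, $\dim\mathsf M(w)\ge\frac14\,\mathsf{mass}_n\cdot\dim V_w$. We conclude by \eqref{main}. \qed

\section{Dimension estimates}\label{final}

\subsection{Overview}
We combine Theorem \ref{spectrum} with Proposition \ref{count}. The spaces in Theorem \ref{growth} are nonzero by Lemma \ref{volume}, so we may assume that $g$ is large. Let $\sqrt g\le r\le g/2$. Then $r$ is large, and both $g$ and $r\log g$ are $O(r^2)$.

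\subsection{The lower bound}
Assume $r<g/2$. Let $s=4\lfloor r/4\rfloor$, and let $w_i=g-2i+\frac32$ for $1\le i\le s$. Since $g\ge2s$, we have $w_i\ge\frac g{2s}(s-i+1)$. Using $w_i-w_j\ge j-i$ and $w_i+w_j\ge w_i$, we find
$$D(w)\ge\prod_{t=1}^{s-1}t!\ \cdot\ \prod_{t=1}^s\Big(\frac{gt}{2s}\Big)^t\, .$$
Therefore $\log D(w)\ge\frac{s^2}2\log(sg)-O(s^2)$. By \eqref{explicit}, \eqref{tw}, and Proposition \ref{count}(ii),
\begin{equation}\label{lower}
\log\dim\N_{g,r}\ge\log\#\T_{g,s}\ge\frac{r^2}2\log(rg)-O(r^2)\, .
\end{equation}

\subsection{The upper bound}
Let $\Psi_{g,r}$ be the set of parameters of the form \eqref{even} which satisfy Theorem \ref{ih}(ii). The weights of each $\pi_i$ in such a parameter are separated and lie in the interval $[g-2r,g]$.

\begin{lem}\label{cuspbound}
Let $w=(w_1>\cdots>w_n)$ be separated and contained in $[g-2r,g]$. The number of symplectic cusp forms with weights $w$ is at most
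$$\exp\Big(\frac{n^2}2\log(rg)+O(n^2+n\log g)\Big)\, .$$
\end{lem}

\begin{proof}
Let $\pi$ be such a form. The forms give independent classes in $\H^*(\SL_{2n}(\zz),W_\pi)$, where $W_\pi$ depends only on $w$. For $n\le8$, this space has dimension $O(\dim W_\pi)=g^{O(1)}$, as required.

Let $n\ge9$. Fix classical eigenforms $f\in S_{2w_1-1}$ and $f'\in S_{2w_2-1}$. They exist because $2w_2-1\ge30$. As cusp forms on $\GL_2$, their weights are $w_1-1$ and $w_2-1$. Define
$$\tau=\begin{cases}\pi&\text{if }n\equiv0,3\pmod4\, ,\\ \pi\oplus f&\text{if }n\equiv2\pmod4\, ,\\ \pi\oplus f\oplus f'&\text{if }n\equiv1\pmod4\, .\end{cases}$$
Then $\tau\in\T(w')$, where $w'$ has length $s\le n+2$ with $s\equiv0,3\pmod4$. In the last two cases, $s$ is odd and the new weights are in positions $2$ and $4$. So $\pi$ always carries all of the $\lceil s/2\rceil$ weights $w'_i$ with $i\equiv s\pmod2$, and $\lceil s/2\rceil$ is even. By Theorem \ref{amf}, the number of forms $\pi$ is at most $\dim\mathsf M(w')$. Since $w'\subset[g-2r,g]$, we have $D(w')\le g^s(4rg)^{\binom s2}$. Proposition \ref{count}(i) completes the proof.
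\end{proof}

To specify an element of $\Psi_{g,r}$, we first distribute the integers $g-2r+1,\ldots,g$ among the summands and choose the $k_i$. There are $e^{O(r\log r)}$ choices, and they determine the weights of all the $\pi_i$. If $\pi_i$ is a form on $\GL_{2n_i}$, then $\sum n_i\le r$. Lemma \ref{cuspbound} gives
\begin{equation}\label{upper}
\log\#\Psi_{g,r}\le\frac{r^2}2\log(rg)+O(r^2)\, .
\end{equation}

\subsection{Proof of Theorem \ref{growth}}
By Theorems \ref{spectrum}(iii) and \ref{ih}(iii),
$$\dim\N_{g,r}\le2^g\cdot\#\Psi_{g,r}\, ,\qquad \dim\N^*(\A_g)\le2^g\cdot\#\Psi_{g,\lfloor g/2\rfloor}\, .$$
The estimate for $\N_{g,r}$ follows from \eqref{lower} and \eqref{upper}. For $r=\frac g2+O(1)$, we have
$$\frac{r^2}2\log(rg)=\frac14\,g^2\log g+O(g^2)\, .$$
The estimate for $\N^*(\A_g)$ follows from \eqref{upper} with $r=\lfloor g/2\rfloor$ and \eqref{lower} with $r=\lfloor(g-1)/2\rfloor$. \qed

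\subsection{Proof of Corollary \ref{gens}}
Suppose that one of the two rings has $G$ homogeneous generators. By \cite[Theorem 33]{HT}, the generators of codimension less than $g-1$ are tautological in cohomology. A nonzero monomial has at most
$$\frac{1}{g-1}\binom{g+1}2\le\frac g2+2$$
factors among the remaining generators. The image of the ring in cohomology therefore has dimension at most $2^{g-1}(G+1)^{g/2+2}$. Its span contains $\N_{g,\lfloor(g-1)/2\rfloor}$. By Theorem \ref{growth}, $\log G\ge\frac g2\log g-O(g)$. \qed

\end{document}
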